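\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\free}{\mathrm{free}}
\newcommand{\fix}{\mathrm{fixed}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Linear Arrow-Debreu Markets in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes an equilibrium of a linear Arrow-Debreu market, to any inverse-polynomial accuracy, in $m^{1+o(1)}$ arithmetic operations. Here $m$ is the number of nonzero utilities and endowments, whose values are assumed to be polynomially bounded. The bound is optimal up to the $o(1)$ term. The best earlier bound we know for this accuracy is Ye's $O(n^4\log(1/\eps))$, for $n$ agents and goods. The main ingredient is an almost-linear time algorithm for network problems in which a flow and a potential are tied together by side constraints.
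\end{abstract}

\section{Introduction}

In an exchange market, agents sell their endowments and use the income to buy the bundles they like best. Arrow and Debreu \cite{AD} proved that prices at which these plans are compatible exist under mild assumptions. The case of linear utilities has long been the main test of how efficiently such prices can be found. Its equilibrium conditions resemble those of a network flow problem, and it is natural to ask whether the problem is as easy as network flow.

For the special case of {\em Fisher markets}, where budgets do not depend on prices, the answer is yes. Their equilibria solve the convex programs of Eisenberg and Gale \cite{EG} and of Shmyrev \cite{Shmyrev}. The second is a flow problem with a separable convex cost, and Chen et al.\ \cite{CKLPPS} solve such problems to high accuracy in almost-linear time.

The bounds for exchange markets are much weaker. Eaves \cite{Eaves} gave a finite algorithm. Jain \cite{Jain} obtained a polynomial one from a convex program that goes back to Nenakov and Primak \cite{NP}, and Ye \cite{Ye} reached accuracy $\eps$ in $O(n^4\log(1/\eps))$ operations by an interior point method. The combinatorial algorithm of Duan and Mehlhorn \cite{DM} was improved to $O(n^7\log^3(nU))$ for integer utilities up to $U$ \cite{DGM}, and Garg and V\'egh \cite{GV} gave a strongly polynomial algorithm. These last three algorithms are exact. There are also approximation schemes \cite{JMS,GK,GO}, whose running times are polynomial in $1/\eps$ and at least of order $nm$.

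Devanur, Garg and V\'egh \cite{DGV} found a flow-type convex program for exchange markets, and expected it to lead to faster algorithms. Their program also shows where the difficulty lies. A price is both a node potential and the amount of money flowing out of that node, so the objective is not separable. This coupling cannot be avoided. If each agent $i$ wants only good $i$, equilibrium prices are the stationary distributions of an arbitrary Markov chain, encoded by the endowments. An almost-linear time algorithm must therefore handle flows and directed Laplacian systems \cite{CKPPRSV} at the same time, although the known fast algorithms for the two are quite different.

In this paper {\em we compute equilibria of linear Arrow-Debreu markets to high accuracy in deterministic almost-linear time}.

\medskip

We now state the model and the results. There are agents $i$ and divisible goods $j$. Agent $i$ owns $w_{ij}\ge0$ units of good $j$, where $\sum_iw_{ij}=1$, and has utility $u_{ij}\ge0$ per unit of it. Every agent has positive utility for some good. The number of nonzero $u_{ij}$ and $w_{ij}$ is $m$, and they all lie in $[1/U,U]$. For $0<\eps\le1/2$, prices $p>0$ and an allocation $x\ge0$ form an {\em $\eps$-equilibrium} if
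\begin{itemize}
\item no good is oversold: $\sum_ix_{ij}\le1$ for all $j$;
\item budgets are respected: $\sum_jp_jx_{ij}\le\sum_jp_jw_{ij}$ for all $i$;
\item bundles are nearly optimal: $\sum_ju_{ij}x_{ij}\ge(1-\eps)\big(\sum_jp_jw_{ij}\big)\max_ju_{ij}/p_j$ for all $i$.
\end{itemize}
Every agent then spends at least a $1-\eps$ fraction of her income, so the unsold goods are worth at most $\eps\sum_jp_j$. Setting $\eps=0$ gives the usual definition of an equilibrium.

We call a number {\em polynomially bounded} if its absolute value lies between $m^{-O(1)}$ and $m^{O(1)}$. We count arithmetic operations and comparisons on real numbers, including evaluations of $\exp$, $\log$ and square roots.

\begin{theorem}\label{thm:main}
If $U$ and $\eps$ are polynomially bounded, an $\eps$-equilibrium can be computed deterministically in $m^{1+o(1)}$ operations.
\end{theorem}

We may pad a market with isolated agents, each of whom owns and wants a private good. This removes the restriction on $U$ and $\eps$.

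\begin{corollary}
For every fixed $\delta>0$, and all $U$ and $\eps$, an $\eps$-equilibrium can be computed deterministically in $O(m^{1+\delta}+(U/\eps)^\delta)$ operations.
\end{corollary}

We do not claim a faster exact algorithm. Exact prices can take $\Omega(m^2)$ bits to write down, as a biased random walk on a path shows.

Theorem~\ref{thm:main} rests on a result about networks. Take two digraphs, and consider all vectors that consist of a (signed) circulation on the first and the differences of a node potential along the arcs of the second. Multiply each coordinate by a fixed polynomially bounded factor. We call the resulting space $X\subseteq\R^E$ a {\em network subspace}. Let $E$ be partitioned into $D$ and $Q$, let $\mathcal D$ be a set of disjoint pairs in $D$, and let $\mathcal Q$ be a set of disjoint pairs in $Q$, called {\em links}. Consider the program
\begin{equation}\tag{SP}\label{SP}
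\begin{aligned}
\min\ F(y)=\ip cy+\sum_{e\in Q}y_e^2&+\sum_{ee'\in\mathcal Q}\sigma_{ee'}^2(y_e-y_{e'})^2\\
y_e&\ge-1\quad\forall e\in D\\
y_e+y_{e'}&\ge0\quad\forall ee'\in\mathcal D\\
y&\in X,
\end{aligned}
\end{equation}
where $c_e\ge1$ for $e\in D$, and each link has a {\em stiffness} $\sigma_{ee'}\ge1$.

\begin{theorem}\label{thm:side}
Suppose that $|E|+\sum_{\mathcal Q}\sigma_{ee'}+\sum_Dc_e+\sum_Qc_e^2\le M$, and that the factors defining $X$ are polynomially bounded in $M$. For every fixed $\eps\in(0,1)$, a deterministic algorithm finds in $M^{1+o(1)}$ operations a point $y\in X$ that violates each inequality of (\ref{SP}) by at most $\eps$ and has $F(y)\le\OPT+\eps M$.
\end{theorem}

The point is that the stiffnesses are {\em added} to the size of the network. An accelerated gradient method would solve a network problem about $\max\sigma_{ee'}$ times, and in our application this maximum can be of order $m$.

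\medskip

Section~\ref{sec:market} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:side}, and Section~\ref{sec:side} proves Theorem~\ref{thm:side}. The two sections can be read independently, and each has its own notation. Section~\ref{sec:previous} explains the connection with the program of \cite{DGV} and the origins of the techniques.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:market}

We follow a short sequence of markets in which consecutive prices differ by a small constant factor. Each market is solved in $O(\log m)$ interior point steps, and each step is an instance of (\ref{SP}). Throughout, $\eta>0$ is a sufficiently small absolute constant.

\subsection{A sequence of subsidized markets}

Let $n$ be the number of agents. For every good, add an agent who owns nothing and wants only that good. Give each original agent a subsidy $\gamma_i=1$ and each new agent a subsidy $\gamma_i=4n/\eta$, and put $\Gamma=\sum_i\gamma_i$. For positive budgets $b$, let $P(b)$ be equilibrium prices of the Fisher market with these agents and budgets. Such prices exist by \cite{EG}. The next fact is standard, and implies that they are unique.

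\begin{claim}
If $b\le b'$, then $p=P(b)$ and $p'=P(b')$ satisfy $p\le p'$.
\end{claim}
\begin{proof}
Suppose that $S=\{j:p_j>p'_j\}$ is nonempty. An agent who buys from $S$ at prices $p$ buys only from $S$ at prices $p'$. Hence $\sum_Sp'_j\ge\sum_Sp_j$, a contradiction.
\end{proof}

The income map $T(b)_i=\sum_jw_{ij}P(b)_j$ is therefore monotone. It is also homogeneous, hence continuous, and it preserves the sum of the coordinates. For $0<\theta<1$, put $b^0(\theta)=\gamma$ and $b^{k+1}(\theta)=\gamma+\theta T(b^k(\theta))$. This sequence increases, and $\|b^k(\theta)\|_1=\Gamma(1+\theta+\dots+\theta^k)$. Its limit satisfies $b(\theta)=\gamma+\theta T(b(\theta))$. Thus $p(\theta)=P(b(\theta))$ is an equilibrium of the market in which each agent spends her subsidy and a $\theta$ fraction of her income.

\begin{claim}\label{cl:path}
Let $\Theta=\log(16\Gamma/(\eta\eps))$. If $\theta\le\theta'\le1-\eps/2$ and $\theta'/\theta\le1+\eta(1-\theta)/(64\Theta)$, then $p(\theta)\le p(\theta')\le e^{\eta/4}p(\theta)$.
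\end{claim}
\begin{proof}
Induction gives $b^k(\theta)\le b^k(\theta')\le(\theta'/\theta)^kb^k(\theta)$. Take $k=\lceil\Theta/(1-\theta')\rceil\le4\Theta/(1-\theta)$. Then $(\theta'/\theta)^k\le e^{\eta/16}$, and $\|b(\theta')-b^k(\theta')\|_1=\Gamma\theta'^{\,k+1}/(1-\theta')\le\eta/8$. All budgets are at least $1$, so $b(\theta)\le b(\theta')\le e^{\eta/4}b(\theta)$. Now apply $P$.
\end{proof}

At $\theta=1/(2\Gamma)$ the original agents have total budget at most $2n$, so every $\log p_j(\theta)$ is within $\eta/2$ of $\log(4n/\eta)$. From there, $O(\log^2m)$ steps as in Claim~\ref{cl:path} lead to $\theta=1-\eps/2$.

\subsection{The gap function}

Fix one of these values of $\theta$, and suppose that we know numbers $q^0_j$ within $\eta/2$ of $q^*_j=\log p_j(\theta)$. For each agent put $q^0_i=\min_j(q^0_j-\log u_{ij})$, and define $q^*_i$ in the same way. Then $|q^0_i-q^*_i|\le\eta/2$ as well.

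We build a digraph with $m'=O(m)$ arcs. Its node set $V$ consists of the agents, the goods and a root $o$. Potentials $q\in\R^V$ always have $q_o=0$. There are two kinds of arcs.
\begin{itemize}
\item A {\em fixed} arc has a prescribed flow $a_e$. These are the arcs $oi$ with $a_{oi}=\gamma_i$, the arcs $ji$ with $a_{ji}=\theta w_{ij}e^{q_j}$ for $w_{ij}>0$, and the arcs $jo$ with $a_{jo}=(1-\theta)e^{q_j}$.
\item A {\em free} arc has a slack $s_e$. These are the arcs $ij$ with $s_{ij}=q_j-q_i-\log u_{ij}$ for $u_{ij}>0$, and two {\em box arcs} for each $v\ne o$, with $s_{ov}=q_v-q^0_v+\eta$ and $s_{vo}=q^0_v+\eta-q_v$.
\end{itemize}
For $e=uv$ write $\nabla\phi_e=\phi_u-\phi_v$ and $\chi_{uv}=\mathbf 1_u-\mathbf 1_v$, and let $\dv f=\sum_ef_e\chi_e$ be the net outflow. Adding $\phi$ to $q$ multiplies $a_{uv}$ by $e^{\phi_u}$ and subtracts $\nabla\phi_e$ from $s_e$.

Let $s^*$ be the slacks at $q^*$. They are nonnegative, and at least $\eta/2$ on box arcs. The equilibrium money flow is a circulation $f^*\ge0$ that takes the prescribed values on fixed arcs and has $f^*_es^*_e=0$ on free arcs.

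A {\em state} is a potential $q$ with positive slacks, together with a positive circulation $f$ whose residuals $r_e=f_e-a_e$ on fixed arcs satisfy $|r_e|\le a_e/2$. Its {\em gap} is
\begin{equation}\label{eq:gap}
G=\sum_\free f_es_e+8\sum_\fix r_e^2/a_e .
\end{equation}

\begin{claim}\label{cl:stable}
In every state, $\phi=q-q^*$ satisfies $\sum_\free f_es^*_e+\frac18\sum_\fix a_e(\nabla\phi_e)^2\le G$.
\end{claim}
\begin{proof}
The box arcs give $\|\phi\|_\infty\le2\eta$. On a fixed arc,
\[
a_e\nabla\phi_e-f^*_e\nabla(e^\phi)_e=a_e\big(\nabla\phi_e-1+e^{-\nabla\phi_e}\big)\ge\tfrac14a_e(\nabla\phi_e)^2 .
\]
On a free arc with $f^*_e>0$ we have $\nabla\phi_e=-s_e<0$. Since $f^*$ is a circulation, it follows that $\sum_\fix f_e^*\nabla(e^\phi)_e\ge0$. Since $f$ is a circulation,
\[
0=\sum_ef_e\nabla\phi_e\ge\sum_\free f_e(s^*_e-s_e)+\sum_\fix\Big(\tfrac14a_e(\nabla\phi_e)^2+r_e\nabla\phi_e\Big).
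\]
Finally, $|r_e\nabla\phi_e|\le\frac18a_e(\nabla\phi_e)^2+2r_e^2/a_e$.
\end{proof}

Fix $M=m^{1+o(1)}$ that is at least $100m'$ and at least the bound on $\sum_\tau\sigma_\tau$ in Lemma~\ref{lem:factor} below. A state is {\em $\mu$-central} if $G\le M\mu$ and $f_es_e\ge\mu$ on all free arcs.

An initial state is easy to find. Take $q=q^0$ on goods and $q=q^0-\eta/2$ on agents, so that all slacks are at least $\eta/2$. Let $\mu=\sum a_e$, and put $f_e=a_e$ on fixed arcs and $f_e=\mu/s_e$ on free arcs. Then balance each node $v\ne o$ by adding flow to one of its box arcs. Box slacks are at most $2\eta$, so $G\le10m'\mu$.

If $\mu$ is polynomially bounded, then so are all flows and slacks of a $\mu$-central state. Indeed, the $a_e$ are polynomially bounded, and $s_e=O(\log m)$. The total slack of a cycle of free arcs does not depend on $q$, so it is at least $\eta/2$. Decomposing $f$ into cycles gives $\|f\|_\infty\le2\sum a_e+2G/\eta$. The lower bounds follow from $f_es_e\ge\mu$.

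\begin{lemma}\label{lem:step}
There is an absolute constant $t>0$ with the following property. From a $\mu$-central state with polynomially bounded $\mu$, we can compute a $(1-t/2)\mu$-central state in $m^{1+o(1)}$ operations.
\end{lemma}

Let us deduce Theorem~\ref{thm:main}. After $O(\log m)$ applications of the lemma, $G$ is below any prescribed inverse polynomial. Claim~\ref{cl:stable}, used on the arcs $jo$, then gives $|q_j-q_j^*|\le\eta/4$ for all goods. By Claim~\ref{cl:path}, these values can serve as $q^0$ for the next $\theta$.

At $\theta=1-\eps/2$, we make $G$ so small that $G$, $\sum|r_e|$ and the total flow on box arcs add up to at most $\eps/10$. This is possible because the box flow is at most $2G/\eta$, by Claim~\ref{cl:stable}. Put $p_j=e^{q_j}$, and $x_{ij}=f_{ij}/((1+\eps/10)p_j)$ for the original agents. By conservation at the goods, no good is oversold. By conservation at agent $i$, whose income is $I_i=\sum_jw_{ij}p_j$, we have $\sum_jf_{ij}\ge0.9+\theta I_i$. Moreover, $u_{ij}/p_j=e^{-q_i-s_{ij}}\le e^{-q_i}$, and
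\[
\sum_jf_{ij}e^{-s_{ij}}\ge\sum_jf_{ij}-G\ge(1-\eps/9)\sum_jf_{ij}.
\]
So her bundle costs at least $\theta I_i/(1+\eps/10)$, and its utility per unit of money is at least $1-\eps/9$ times the best possible. Scaling down the bundles that exceed their budgets gives an $\eps$-equilibrium. It remains to prove Lemma~\ref{lem:step}.

\subsection{Factoring the directed Laplacian}

For a positive circulation $f$, define
\[
L\phi=\sum_{e=uv}f_e\phi_u\chi_e,\qquad \En(\phi)=\sum_ef_e(\nabla\phi_e)^2=2\ip\phi{L\phi}.
\]
The operator $L$ describes how money flows respond to a change in prices. We write it as a sum of terms, each of which sends a flow across one pair of nodes in proportion to the potential difference across another pair. These terms will become links.

\begin{lemma}\label{lem:factor}
Let $f$ be a positive, polynomially bounded circulation on a connected digraph with $O(m)$ arcs. In $m^{1+o(1)}$ operations we can find a set $\hat V\supseteq V$ and a list of terms $\tau$ with the following properties. Each term consists of two vectors $\chi_\tau,\chi'_\tau$ of the form $\chi_{uv}$ with $u,v\in\hat V$, a polynomially bounded $\kappa_\tau>0$, and a number $\sigma_\tau\ge1$.
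\begin{enumerate}[(i)]
\item $\sum_\tau\sigma_\tau\le m^{1+o(1)}$.
\item $\sum_\tau\kappa_\tau\ip{\chi'_\tau}\phi\chi_\tau=L\phi$ for all $\phi\in\R^{\hat V}$, where the right side is zero outside $V$.
\item Every $\phi\in\R^V$ has an extension to $\hat V$ with $\sum_\tau\frac{\kappa_\tau}{\sigma_\tau}\big(\ip{\chi_\tau}\phi^2+\ip{\chi'_\tau}\phi^2\big)\le\En(\phi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work with graphs $H$ that have weights $c>0$ and a signed circulation $a$ with $|a|\le c$. Initially $a=c=f$. Put
\[
\En_H(\phi)=\sum_ec_e(\nabla\phi_e)^2,\qquad S(a)\phi=\tfrac12\sum_{e=uv}a_e(\phi_u+\phi_v)\chi_e .
\]
Neither changes if we reverse an edge and negate its flow, or merge parallel edges by adding their weights and flows. Since $L\phi=S(f)\phi+\frac12\sum_ef_e\ip{\chi_e}\phi\chi_e$, the task is to factor $S(f)$. The {\em resistance} of a walk is the sum of $1/c_e$ over its edges.

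For the unit circulation along a closed walk $W$ through a node $z$,
\[
S(W)\phi=\tfrac12\sum_{uv\in W}\big(\ip{\chi_{uz}}\phi+\ip{\chi_{vz}}\phi\big)\chi_{uv}.
\]
Call a family of closed walks with weights $c_W$ {\em $K$-light} if each walk has at most $K$ edges and resistance at most $K/c_W$, and each edge is on at most $K$ walks. For such a family and $|a_W|\le c_W$, the identity expresses $S(\sum a_WW)$ by $O(K)$ terms per walk. Writing $a_W=(2c_W+a_W)-2c_W$ makes their coefficients $\kappa_\tau=\Theta(c_W)$. By Cauchy--Schwarz along each walk,
\begin{equation}\label{eq:light}
\sum_\tau\kappa_\tau\big(\ip{\chi_\tau}\phi^2+\ip{\chi'_\tau}\phi^2\big)=O(K^3)\,\En_H(\phi),
\end{equation}
where $H$ is the graph containing the walks.

Fix an integer $d$ and let $k=m^{1/d}$. We shrink the graph in rounds of two steps, and each step changes the circulation by a light family. We use two deterministic almost-linear time algorithms, with a parameter $\lambda=m^{o(1)}$. The first finds a spanning tree of average stretch at most $\lambda$ \cite{EEST}; the {\em stretch} of $e$ is $c_e$ times the resistance of the tree path $T[e]$ between its ends. The second finds, in an unweighted graph, node-disjoint subgraphs of conductance at least $1/\lambda$ that contain half of the edges \cite{CGLNPS}.

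\smallskip
{\em Reducing the nodes.} Let $H$ have $N$ edges, and root such a tree $T$. Each edge places a load of one plus its stretch on both of its ends. Put $K=4k\lambda$. Going bottom-up, mark a node and cut off its remaining subtree whenever that subtree has load above $K$. The marked nodes, their lowest common ancestors and the root are called {\em portals}. There are at most $2N/k+1$ portals, and only one if $N\le k$. Each component $Z$ of $T$ without the portals has load at most $K$ and is adjacent to at most two portals.

If $Z$ is adjacent to two portals, let $P_Z$ be the path between them. The {\em congestion} of an edge of $P_Z$ is the sum of $c_e$ over the pairs $(e,u)$ such that $u\in Z$ is an end of $e$ and $T[e]$ uses that edge. Delete an edge of $P_Z$ of least congestion. Its congestion times the resistance of $P_Z$ is at most the load of $Z$. Delete also the tree edges that join two portals. In the remaining forest, each node $u$ is connected to exactly one portal $\pi(u)$, by a path whose resistance we call $R(u)$.

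Call $e=uv$ {\em crossing} if $\pi(u)\ne\pi(v)$. If $e$ is crossing and $u\in Z$, then $T[e]$ contains either the path from $u$ to $\pi(u)$ or the deleted edge of $P_Z$. In the second case that path lies in $T[e]\cup P_Z$. Hence
\[
\sum_{e\text{ crossing}}\ \sum_{u\in e\cap Z}c_eR(u)\le2K .
\]
Let $H'$ have an edge $\pi(u)\pi(v)$, with weight $c_e$ and flow $a_e$, for each crossing $e=uv$. These flows form a circulation $a'$. The last inequality and Cauchy--Schwarz give $\En_{H'}\le O(K)\En_H$.

Close each edge $e$ of $H$ to a walk $W_e$ of weight $c_e$, using the forest and, if $e$ is crossing, its image in $H'$. This family is $O(K)$-light in $H\cup H'$. The circulation $a-a'-\sum_ea_eW_e$ is supported on the forest, so it is zero.

\smallskip
{\em Reducing the edges.} Merge parallel edges of $H'$, and group the edges into $O(\log m)$ classes in which weights differ by a factor at most $2$. Split each class into subgraphs of conductance at least $1/\lambda$, with each node in $O(\log m)$ of them. Give each subgraph a new node $z$, and replace each of its edges $uv$ by $uz$ and $zv$, with the same weight and flow. The circulation changes by a $3$-light family of triangles. Extend $\phi$ to $z$ by its degree-weighted mean over the subgraph. By Cheeger's inequality, the energy grows by a factor $O(\lambda^2)$. After merging parallel edges, $O(\log^2m)$ edges per portal remain.

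\smallskip
Thus, for some $\lambda'=m^{o(1)}$, the graph after $i$ rounds has $O(m(\lambda'/k)^i)$ edges and energy at most $(k\lambda')^i\En(\phi)$. It stays connected, and its weights stay polynomially bounded. For large $m$, no edges remain after $d+1$ rounds. For the terms created from the $i$-th graph, (\ref{eq:light}) is at most $(k\lambda')^{i+5}\En(\phi)$, and we give them $\sigma_\tau=(d+2)(k\lambda')^{i+5}$. The terms of $L-S(f)$ get $\sigma_\tau=d+2$. Then (ii) and (iii) hold, and $\sum\sigma_\tau\le m^{1+O(1/d)+o(1)}$. Letting $d$ grow slowly gives (i).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:step}}

Put $\bar G=M\mu$, and apply Lemma~\ref{lem:factor} to the current circulation $f$. The constants hidden in $O(\cdot)$ below do not depend on $t$ or $\eta$.

\paragraph{The step problem.} The variables are a potential $\phi\in\R^{\hat V}$ with $\phi_o=0$, a number $g_e$ for each arc, and a number $\xi_\tau$ for each term. They are subject to
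\begin{equation}\label{eq:cons}
\dv g+\sum_\tau\kappa_\tau\xi_\tau\chi_\tau=0 .
\end{equation}
On free arcs write $\lambda_e=g_e/f_e$ and $\rho_e=-\nabla\phi_e/s_e$. We require $\lambda_e,\rho_e\ge-1$, and also $\lambda_e+\rho_e\ge0$ if $f_es_e\le2\mu$. Put $\phi_\tau=\ip{\chi'_\tau}\phi$ and $\mathcal M=\sum_\tau\kappa_\tau\sigma_\tau(\xi_\tau-\phi_\tau)^2$. We minimize
\[
\mathcal F=\sum_\free f_es_e(1+\lambda_e+\rho_e)+16\sum_\fix\frac{(r_e+g_e)^2}{a_e}+\frac{\En(\phi)}8+\sum_\tau\frac{\kappa_\tau}{16\sigma_\tau}(\xi_\tau^2+\phi_\tau^2)+64\mathcal M .
\]

\begin{claim}
The minimum is at most $2m'\mu+G/4\le0.27\,\bar G$.
\end{claim}
\begin{proof}
There are $\phi\in\R^V$ and $g$ with
\[
\dv g+L\phi=0,\qquad g_e=-r_e\ \text{ on fixed arcs},\qquad f_e+g_e=\frac{2\mu}{s_e-\nabla\phi_e}>0\ \text{ on free arcs}.
\]
Indeed, the last two conditions make $\dv g$, on $V\setminus\{o\}$, the gradient of a function $B(\phi)$ that equals $-2\mu\sum\log(s_e-\nabla\phi_e)$ plus a linear term. Because of the box arcs, $B$ is a strictly convex barrier on a bounded polytope. The map $\phi\mapsto\arg\min_{\phi'}(B(\phi')+\ip{L\phi}{\phi'})$ is continuous, and Brouwer's theorem gives a fixed point. The equation at $o$ follows from the others.

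Taking the inner product of $\dv g+L\phi=0$ with $\phi$ gives
\[
\sum_\free f_es_e\lambda_e\rho_e=\tfrac12\En(\phi)-\sum_\fix r_e\nabla\phi_e\ge\tfrac14\En(\phi)-\sum_\fix r_e^2/f_e\ge\tfrac14\En(\phi)-\tfrac14G .
\]
We also have $f_es_e(1+\lambda_e)(1+\rho_e)=2\mu$. Therefore $\sum f_es_e(1+\lambda_e+\rho_e)+\frac14\En(\phi)\le2m'\mu+G/4$, and the constraints $\lambda_e+\rho_e\ge0$ hold by the AM--GM inequality. Extend $\phi$ by Lemma~\ref{lem:factor}(iii) and take $\xi_\tau=\phi_\tau$.
\end{proof}

Equation (\ref{eq:cons}) describes a circulation in a graph with one extra arc per term. Divide $\mathcal F$ by $\mu$, drop its constant term, and scale the squared variables so that their coefficients are $1$. The result is an instance of (\ref{SP}). The set $D$ consists of the $\lambda_e$ and $\rho_e$, with costs $f_es_e/\mu\ge1$. The links are the pairs $(\xi_\tau,\phi_\tau)$, with stiffness $32\sigma_\tau$. We have $\sum_Dc_e\le2M$ and $\sum_Qc_e^2=64\sum r_e^2/(\mu a_e)\le8M$, so the instance has size $O(M)$. Theorem~\ref{thm:side} gives a solution with $\mathcal F\le\bar G/3$ that violates the inequalities by at most $1/100$.

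\paragraph{Returning to the original graph.} By Lemma~\ref{lem:factor}(ii),
\[
-\dv g-L\phi=\sum_\tau\kappa_\tau(\xi_\tau-\phi_\tau)\chi_\tau .
\]
This vector is supported on $V$. By (iii) and Cauchy--Schwarz, its inner product with any $\phi'\in\R^V$ is at most $\sqrt{\mathcal M\En(\phi')}$. So the electrical flow with this divergence, for conductances $f$, has energy at most $\mathcal M$. We approximate it with the deterministic Laplacian solver of \cite{CGLNPS}, which reaches inverse-polynomial relative error in almost-linear time, and route the remaining error on a spanning tree. This yields $z$ with
\begin{equation}\label{eq:z}
\dv(g+z)+L\phi=0,\qquad\sum_ez_e^2/f_e\le2\mathcal M .
\end{equation}

On a free arc, let $\hat z_e$ be the point of $[-f_e/100,f_e/100]$ nearest to $z_e$, and put $\hat g_e=g_e+\hat z_e$ and $\hat\lambda_e=\hat g_e/f_e$. On a fixed arc, let $\hat r_e$ be the point of $[-a_e/2,a_e/2]$ nearest to $r_e+g_e+z_e$, and put $\hat g_e=\hat r_e-r_e$. We claim that
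\begin{equation}\label{eq:small}
\En(\phi)+\|\hat g-g-z\|_1+\sum_e|\hat g_e\nabla\phi_e|=O(\bar G).
\end{equation}
The first sum in $\mathcal F$ is at least $-2\bar G$. Hence every other part of $\mathcal F$ is $O(\bar G)$, and so is $\sum f_es_e(|\lambda_e|+|\rho_e|)$. Truncating a number $x$ to $[-b,b]$ changes it by at most $x^2/b$, and this bounds $\|\hat g-g-z\|_1$.

For the last sum in (\ref{eq:small}), Cauchy--Schwarz handles $z$ and the fixed arcs. What remains is $\sum_\free f_es_e|\lambda_e\rho_e|$. By (\ref{eq:z}), the same sum without absolute values equals
\[
\tfrac12\En(\phi)+\sum_\fix g_e\nabla\phi_e+\sum_ez_e\nabla\phi_e=O(\bar G).
\]
In its negative terms $|\lambda_e\rho_e|\le2(|\lambda_e|+|\rho_e|)$, because $\lambda_e,\rho_e\ge-2$. This proves (\ref{eq:small}).

\paragraph{The new state.} Put $q'=q+t\phi$, and $f'_e=(f_e+t\hat g_e)e^{t\phi_u}$ for $e=uv$. The new slacks are $s'_e=s_e(1+t\rho_e)>0$, and the box arcs give $\|\phi\|_\infty\le4\eta$. On fixed arcs $r'_e/a'_e=((1-t)r_e+t\hat r_e)/a_e\in[-\frac12,\frac12]$. Since $(L\phi)_v=-\sum_{e=uv}f_e\nabla\phi_e$, equation (\ref{eq:z}) gives
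\[
e^{-t\phi_v}(\dv f')_v=t\dv(\hat g-g-z)_v-\sum_{e=uv}\Big(f_e\big(e^{t\nabla\phi_e}-1-t\nabla\phi_e\big)+t\hat g_e\big(e^{t\nabla\phi_e}-1\big)\Big).
\]
So $\|\dv f'\|_1=O(t\bar G)$ by (\ref{eq:small}). We restore conservation by adding flow to box arcs, which adds $O(\eta t\bar G)$ to the gap.

Note that $8\hat r_e^2/a_e\le16(r_e+g_e)^2/a_e+24z_e^2/f_e$. By convexity of the square and (\ref{eq:small}), the new gap is at most
\begin{align*}
&e^{4\eta t}\Big(\sum_\free f_es_e(1+t\hat\lambda_e)(1+t\rho_e)+8\sum_\fix\frac{(1-t)r_e^2+t\hat r_e^2}{a_e}\Big)+O(\eta t\bar G)\\
&\qquad\le e^{4\eta t}\Big((1-t)G+t\mathcal F+\frac{t\bar G}{100}+O(t^2\bar G)\Big)+O(\eta t\bar G)\ \le\ (1-t/2)\bar G,
\end{align*}
provided that $t$ and $\eta$ are small enough.

Finally, $f'_es'_e\ge e^{-4\eta t}f_es_e(1+t\hat\lambda_e)(1+t\rho_e)$, where $\hat\lambda_e,\rho_e\ge-2$. If $f_es_e>2\mu$, this exceeds $\mu$. Otherwise $\hat\lambda_e+\rho_e\ge-1/50$. Then $(1+t\hat\lambda_e)(1+t\rho_e)\ge1-t/50-4t^2$, as one sees by distinguishing whether one of the two numbers exceeds $2$. In both cases $f'_es'_e\ge(1-t/2)\mu$. \qed

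\section{Proof of Theorem~\ref{thm:side}}\label{sec:side}

We decrease a penalized objective by many small moves. Moves along single cycles and cuts do not suffice, because the two ends of a stiff link must move together. We therefore keep a guess $z$ of the optimal values on the links, and a point $Y\in X$ that nearly agrees with it. If neither a cycle, a cut nor the direction towards $Y$ makes progress, we obtain a linear function that shows how the guess is wrong. A regret bound then limits how often this can happen.

We fix an integer $d$ and prove the bound $M^{1+O(1/d)+o(1)}$. The theorem follows by letting $d$ grow slowly. Hidden constants may depend on $d$ and $\eps$, except those in exponents. Put $\beta=\eps^{-1}\log(40M/\eps)$. Let $k$ be the least integer such that $N=k^d\ge C_0\beta M$, where $C_0$ is a sufficiently large constant.

\subsection{Minimum-ratio cycles and cuts}

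For lengths $\ell\ge1$ on $E$, write
\[
\|x\|_\ell=\sum_e\ell_e|x_e|,\qquad\|g\|^*_\ell=\max\{\ip gx:x\in X,\ \|x\|_\ell\le1\}.
\]
We use the dynamic minimum-ratio cycle structure of Chen et al.\ \cite[Section~3]{CKLMP} and the minimum-ratio cut structure of van den Brand et al.\ \cite[Theorem~5.4]{BCKLMPS}, in the following combined form.

\begin{theorem}[\cite{CKLMP,BCKLMPS}]\label{thm:ds}
There are $\alpha=M^{o(1)}$ and a deterministic data structure that stores a gradient $g$ and lengths $\ell\ge1$, with entries of size at most $M^{O(1)}$, and a register $x\in X$. It supports the following operations.
\begin{itemize}
\item Update $g_e$ and $\ell_e$, or read $x_e$, for a given $e$.
\item Select, implicitly, a direction $\Delta\in X$ with $\|\Delta\|_\ell\le1$, and return $\ip g\Delta$. If $\|g\|_\ell^*\ge1$, then $\ip g\Delta\le-\|g\|^*_\ell/\alpha$.
\item Add $\tau\Delta$ to $x$, for a given step size $\tau\in[0,1]$. This returns a list of coordinates that includes every $e$ for which $\ell_ex_e$ has changed by at least $1$ since $e$ was last updated or listed.
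\end{itemize}
Any $T$ operations, including their lists, take time $(M+T)M^{o(1)}$.
\end{theorem}

We run the two structures on the two graphs defining $X$ and take the better direction. A cycle is represented by a few paths in dynamic forests, and a cut by a subtree of a tree cut sparsifier. The register is kept on top of these trees and does not affect them. Consequently, another copy that receives the same updates and selection calls chooses the same directions, whatever step sizes it is given. We call this a {\em replay}. By scaling $g$ and $x$, we may replace the thresholds $1$ in the theorem by other values. A step that exceeds the listing threshold is split into smaller ones.

\subsection{Two subroutines}

Let $1\le\ell\le N$ and $J\subseteq E$. For $0\le j\le d$, let $\ell^j$ equal $\min(\ell,k^j)$ on $J$ and $\ell$ elsewhere. Thus $\ell^d=\ell$, and $\ell^0=1$ on $J$. In the next two lemmas, $\Lambda=\alpha^{O(d^2)}=M^{o(1)}$. The subroutines start from structures that already hold $\ell$ and the relevant gradient. They use $k^{O(1)}|J|$ operations of Theorem~\ref{thm:ds} and update only coordinates in $J$. Both lemmas are trivial if $J$ is empty.

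\begin{lemma}\label{lem:extract}
If $\|p\|_\ell^*\le1$, we can find $h$, supported on $J$, with $|h|\le\Lambda\ell$ and $\|p-h\|^*_{\ell^0}\le\Lambda$.
\end{lemma}

\begin{lemma}\label{lem:project}
Let $b$ be supported on $J$, and let $B\ge\|b\|_1$ be positive. We can find $C\in X$, a number $R$, and $\zeta$ supported on $J$, such that
\[
\|C-b\|_\ell\le R\le\Lambda(B+\ip\zeta b),\qquad\ip\zeta b\ge0,\qquad|\zeta|\le\ell,\qquad\|\zeta\|^*_{\ell^0}\le1 .
\]
The vector $C$ is given implicitly, as a sum of steps of total size at most $R$ taken with lengths at least $\ell^0$. If the structure holds a gradient $p$ with $|p|\le1$, we also obtain $\ip pC$.
\end{lemma}

Both proofs use the following {\em relaxation at stage $j$}, for $1\le j\le d$. Let
\[
P(x)=\sum_{e\in J}\sqrt{\kappa_e^2+(\ell^j_e)^2(x_e-a_e)^2},\qquad\text{where all }\kappa_e\ge\kappa>0,
\]
and put $\tau=\kappa/(8k^2)$. Run the structure with lengths $\ell^{j-1}$, listing threshold $\tau$ and gradient $p+\tilde r$. Here $\tilde r_e$ is set to $\partial_eP(x)$ at the start and whenever $e\in J$ is listed. As long as the selected direction has $\ip{p+\tilde r}\Delta\le-2$, add $\tau\Delta$ to $x$.

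Since $\partial_e^2P\le k^2(\ell_e^{j-1})^2/\kappa$, we have $|\nabla P-\tilde r|\le\ell^{j-1}/4$ throughout. Therefore
\begin{equation}\label{eq:relax}
\ip{p+\nabla P}\Delta\le-\tfrac74\ \text{ along every step},\qquad\|p+\nabla P(x)\|^*_{\ell^{j-1}}\le3\alpha\ \text{ at the end}.
\end{equation}
Also, $|\nabla P|\le\ell^j$ everywhere.

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
Suppose that $\|p\|^*_{\ell^j}\le1$. By duality, some $\xi$ with $|\xi|\le\ell^j$ agrees with $p$ as a functional on $X$. Relax at stage $j$ from $x=0$, with $a=0$ and $\kappa_e=1$. The function $P(x)+\sum_J\xi_ex_e$ is nonnegative and starts at $|J|$. The coordinates outside $J$ contribute at most $1$ in absolute value to $\ip\xi\Delta$, so by (\ref{eq:relax}) each step lowers this function by at least $3\tau/4$. Hence there are $O(k^2|J|)$ steps. At the end, $h=-\nabla P(x)$ satisfies $|h|\le\ell^j$ and $\|p-h\|^*_{\ell^{j-1}}\le3\alpha$. Apply this for $j=d,\dots,1$, rescaling each time. The lemma follows, with $\Lambda_1=(6\alpha)^d$ in place of $\Lambda$.
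\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:project}]
Start with $C^0=0$ and $R_0=B$. At stage $j$ we construct $C^j$ and $R_j$, where $R_j$ bounds both $\|C^j-b\|_{\ell^j}$ and the total size of the steps so far.

Let $b'$ be the restriction of $b-C^{j-1}$ to $J$, let $\kappa=R_{j-1}/|J|$, and let $\kappa_e=\kappa+\ell_e^{j-1}|b'_e|$. Begin with $x=a=0$, so that $P\le2R_{j-1}$. Repeat the following $k^2$ times: record $r=-\nabla P(x)$, add $b'/k^2$ to $a$, and relax. Let $\bar r$ be the mean of the recorded vectors. Since $|p|\le1$, (\ref{eq:relax}) gives $\|\bar r\|^*_{\ell^{j-1}}\le4\alpha$, and each step lowers $P$ by at least $3\tau/4$. Each change of $a$ raises $P$ by at most
\[
\frac{\ip r{b'}}{k^2}+\sum_{e\in J}\frac{(\ell_e^jb'_e)^2}{2k^4\kappa_e}\le\frac{\ip r{b'}+R_{j-1}}{k^2}.
\]
So the final value of $P$ and the total size of the steps add up to at most $2(3R_{j-1}+\ip{\bar r}{b'})$. We may thus take
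\[
C^j=C^{j-1}+x,\qquad R_j=7R_{j-1}+2\ip{\bar r}{b'}.
\]
As $\ip{\bar r}{b'}\le kR_{j-1}$, the stage has $O(k^3|J|)$ steps.

Put $\Lambda_2=4\alpha\Lambda_1$. On a separate copy of the structure, apply Lemma~\ref{lem:extract} to $\bar r/(4\alpha)$ and the lengths $\ell^{j-1}$. After rescaling, we get $\zeta_j=\bar r-h$ with $|h|\le\Lambda_2\ell^{j-1}$ and $\|\zeta_j\|^*_{\ell^0}\le\Lambda_2$. Then
\[
\ip{\zeta_j}b=\ip{\bar r}{b'}-\ip h{b'}+\ip{\zeta_j}{C^{j-1}}\ge\ip{\bar r}{b'}-2\Lambda_2R_{j-1}.
\]
Hence $R_j\le(7+4\Lambda_2)R_{j-1}+2\ip{\zeta_j}b$. Return $C=C^d$ and $R=R_d$. As $\zeta$, return whichever of $0$ and the vectors $\zeta_j/(2\Lambda_2)$ has the largest inner product with $b$.

Finally, the structure returns $\ip{p+\tilde r}\Delta$ at every step. We read $x_e$ whenever $\tilde r_e$ changes, so we know the total contribution of $\tilde r$. Subtracting it leaves $\ip pC$.
\end{proof}

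\subsection{The algorithm}

Write the inequalities of (\ref{SP}) as $s_j(y)\ge0$, and let $a_j=\nabla s_j$. There are at most $3M/2$ of them. Let $y^*$ be an optimal solution, and put
\[
\psi_j(y)=\tfrac\eps4e^{-\beta s_j(y)},\qquad\Phi(y)=F(y)+\sum_j\psi_j(y).
\]
Since $0$ is feasible, both $\Phi(0)$ and $\Phi(y^*)$ are at most $M$.

\begin{claim}\label{cl:level}
If $\Phi(y)\le2M$, then $y$ violates no inequality by more than $\eps$, $\Phi(y)\ge-5M$, and
\[
\|y\|_1+\sum_Qy_e^2+\sum_{\mathcal Q}\sigma_{ee'}^2(y_e-y_{e'})^2+\sum_j\psi_j(y)=O(M).
\]
\end{claim}
\begin{proof}
If all violations are at most $1$, then $\ip cy\ge\sum_D|y_e|-\frac12\sum_Qy_e^2-5M$, which gives the last two assertions. A point whose largest violation equals $\eps$ has some $\psi_j=10M$, and so $\Phi\ge5M$. The convex set $\{\Phi\le2M\}$ contains $0$ and no such point, so it contains no point with a larger violation.
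\end{proof}

The algorithm starts at $y=0$ and never increases $\Phi$. The point $y$ is stored implicitly. We keep an explicit {\em snapshot} $\tilde y$ such that $x=y-\tilde y$ satisfies
\begin{equation}\label{eq:close}
|x_e|\le\nu^2\quad\forall e\in E,\qquad\sigma_{ee'}|x_e-x_{e'}|\le\nu^2\quad\forall ee'\in\mathcal Q .
\end{equation}
Here, for a constant $C_1$ that is sufficiently large in terms of $C_0$,
\[
\delta=\frac1{C_1\beta},\qquad\delta_i=\frac\delta{(13\Lambda^2)^{i+1}}\quad(-1\le i\le d),\qquad\nu=\frac{\delta_d}\alpha=M^{-o(1)} .
\]
A {\em refresh} copies $y$ to $\tilde y$ on one pair of $\mathcal D\cup\mathcal Q$ or on one unpaired coordinate. The snapshot determines the gradient $g=\nabla\Phi(\tilde y)$ and the local norm
\[
\|x\|_{\rm loc}=\|x\|_1+\sum_j\beta\psi_j(\tilde y)|\ip{a_j}x|+\sum_{\mathcal Q}\sigma_{ee'}|x_e-x_{e'}| .
\]
It also determines the lengths. A coordinate in a link has $\ell_e=1+\sigma_{ee'}$. Any other coordinate has $\ell_e=1+\sum\beta\psi_j(\tilde y)$, summed over the inequalities that involve $e$. Thus $\|x\|_{\rm loc}\le\|x\|_\ell$.

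A change of $O(\nu^2)$ in each coordinate changes each $\psi_j$ by a factor $1+O(\beta\nu^2)$. Together with Claim~\ref{cl:level} and Cauchy--Schwarz, this gives
\begin{gather}
\|y\|_{\rm loc}+\sum_e\ell_e=O(\beta M),\qquad|\ip g{y-\tilde y}|+|\Phi(y)-\Phi(\tilde y)|=O(\beta\nu^2M),\label{eq:bounds}\\
|\ip{\nabla\Phi(y')-g}x|=O(\beta\nu^2)\|x\|_{\rm loc}\qquad\text{whenever }\|y'-y\|_{\rm loc}\le\nu^2 .\label{eq:smooth}
\end{gather}

The algorithm runs in {\em epochs} of $N$ rounds. For $0\le i\le d$, an epoch is divided into $k^i$ {\em windows of depth $i$}, each of $N/k^i$ consecutive rounds. The windows form a tree whose leaves are the rounds. Let $V_e$ be the value of $\ell_e$ at the start of the epoch, plus the total variation of $\ell_e$ since then.

A link has {\em class} $i$ if $k^{i-1}<1+\sigma_{ee'}\le k^i$. The guess $z$ has a single value $z_e=z_{e'}$ on each link, and is zero on all other coordinates. The values of each class are kept in a Euclidean ball of radius $O(\sqrt M)$ about $0$. By Claim~\ref{cl:level}, we can choose the radius so that the ball contains the values $y^*_e$, taken at one end of each link. By the choice of $C_0$, we have $\|z\|_1+\|y\|_{\rm loc}\le N$. Each epoch starts with $\tilde y=y$ and $z=0$, and traverses the tree as follows.

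\paragraph{Opening a window $v$ of depth $i$ with parent $u$.} Let $z_v$ be the current guess. Define lengths $\ell_v$ by $\ell_v(e)=\ell_e$ if $V_e\le k^i$, and $\ell_v(e)=1$ otherwise. Let
\[
J_v=\{e:\ V_e>k^{i-1},\text{ or $\ell_e$ has changed since $u$ was opened}\}.
\]
Let $b_v$ be the restriction of $z_v-Y_u$ to $J_v$. Apply Lemma~\ref{lem:project} to $\ell_v$, $J_v$, $b_v$ and $B=3\rho_u$, obtaining $C_v$, $R$ and $\zeta_v$. Put
\[
Y_v=Y_u+C_v,\qquad\rho_v=\rho_u+R .
\]
At the root $J_v=E$, and we use $Y_u=z_u=0$ and $\rho_u=N$.

\paragraph{A round $v$.} After opening the leaf $v$, select a direction $\Delta$ for the current $g$ and $\ell$.
\begin{enumerate}[(a)]
\item If $\ip g\Delta\le-\nu$, add $\nu^2\Delta$ to $y$.
\item Otherwise, if $\ip g{Y_v-\tilde y}\le-\nu\rho_v$, add $\frac{\nu^2}{2\rho_v}(Y_v-y)$ to $y$.
\item Otherwise the round is {\em idle}.
\end{enumerate}
Then restore (\ref{eq:close}) by refreshes, as described in Section~\ref{sec:impl}.

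\paragraph{Closing a window $v$ of depth $i$.} Let $\omega_v$ be the number of its idle rounds. At a leaf, let $p_v=g$ if the round is idle and $p_v=0$ if not. At any other window, let $p_v$ be the sum of $p_w-h_w$ over its children $w$. If $\omega_v=0$, put $h_v=0$. Otherwise apply Lemma~\ref{lem:extract} to $\ell_v$, $J_v$ and $p_v/(\omega_v\delta_i)$, obtaining $h$, and put
\[
h_v=\omega_v\delta_i\,(h+12\Lambda^2\zeta_v).
\]
For each link $ee'$ of class $i$, let $H_v(ee')$ be the sum of $h_w(e)+h_w(e')$ over $w=v$ and all descendants $w$ of $v$. Subtract $H_v/(\delta N)$ from the guesses of class $i$, and project them back onto their ball.

\medskip

The algorithm stops after the first epoch in which at least half of the rounds are idle.

\subsection{Correctness}

We first check, by induction over time, that the steps are well defined and that each move has local norm at most $\nu^2$.

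A refresh changes $\beta\psi_j(\tilde y)$ by at most $2\beta$ times the contribution of inequality $j$ to the local norms of the moves since the previous refresh. With (\ref{eq:bounds}), this gives
\begin{equation}\label{eq:var}
\sum_eV_e\le O(\beta M)+4\beta\nu^2N\le N .
\end{equation}
In particular, $\ell_v=\ell$ at every leaf.

Outside $J_v$ we have $\ell_v=\ell_u$ and $z_v=z_u$. If $\|Y_u-z_u\|_{\ell_u}\le\rho_u$, then $\|b_v\|_1\le\rho_u+2N\le3\rho_u$, and Lemma~\ref{lem:project} gives
\begin{equation}\label{eq:primal}
\|Y_v-z_v\|_{\ell_v}\le\rho_v,\qquad\|C_v\|_{\ell_v^0}\le\rho_v,\qquad\rho_v\le4\Lambda\big(\rho_u+\ip{\zeta_v}{b_v}\big).
\end{equation}
At a leaf, $\|Y_v-y\|_{\rm loc}\le\rho_v+\|z\|_1+\|y\|_{\rm loc}\le2\rho_v$. So both kinds of move have local norm at most $\nu^2$. By (\ref{eq:bounds}) and (\ref{eq:smooth}), each move lowers $\Phi$ by at least $\nu^3/4$. Hence there are $O(\nu^{-3})=M^{o(1)}$ epochs.

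In an idle round $\|g\|^*_\ell\le\alpha\nu=\delta_d$. Since $\ell^0_v\le\ell_u$, induction up the tree gives, at depth $i$,
\begin{equation}\label{eq:dual}
\|p_v\|^*_{\ell_v}\le\omega_v\delta_i,\qquad\|p_v-h_v\|^*_{\ell^0_v}\le\omega_v\delta_{i-1},\qquad|h_v|\le\omega_v\delta\,\ell_v .
\end{equation}
So the calls to Lemma~\ref{lem:extract} are valid as well.

Now fix an epoch. For an idle round $s$, let $g_s$ and $\tilde y_s$ be its gradient and snapshot. Sums over $s$ range over the idle rounds, and sums over $v$ over all windows.

\begin{claim}\label{cl:telescope}
$\sum_s\ip{g_s}{\tilde y_s-y^*}\le\sum_v\ip{h_v}{z_v-y^*}+O(\delta N^2)$.
\end{claim}
\begin{proof}
Let $v$ have depth $i$ and parent $u$. Note that $\ip{\zeta_v}{Y_v-z_v-C_v}=-\ip{\zeta_v}{b_v}$. By Lemma~\ref{lem:extract} and (\ref{eq:primal}),
\[
\ip{h_v}{Y_v-z_v}+\ip{p_v-h_v}{C_v}\le\omega_v\delta_i\big(2\Lambda\rho_v-12\Lambda^2\ip{\zeta_v}{b_v}\big)\le\omega_v(\delta_{i-1}\rho_u-\delta_i\rho_v).
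\]
Since $Y_v=Y_u+C_v$, this can be written as
\[
\ip{p_v}{Y_v-y^*}+\omega_v\delta_i\rho_v\le\ip{h_v}{z_v-y^*}+\ip{p_v-h_v}{Y_u-y^*}+\omega_v\delta_{i-1}\rho_u .
\]
Summed over the children of $u$, the last two terms give the left side for $u$. So the sum over all windows telescopes. At the root, these two terms are at most $\delta N(\|y^*\|_1+N)$, by (\ref{eq:dual}). At an idle leaf the left side is at least $\ip{g_s}{\tilde y_s-y^*}$, because test (b) failed and $\nu\le\delta_d$. At the other leaves it is zero.
\end{proof}

Put $Z_s=\sum_j\beta\psi_j(\tilde y_s)s_j(y^*)\ge0$. This quantity may be large, but it will cancel.

\begin{claim}\label{cl:regret}
$\sum_v\ip{h_v}{z_v-y^*}\le\sum_sZ_s+O(\delta N^2)$.
\end{claim}
\begin{proof}
We use the bound on $|h_v|$ in (\ref{eq:dual}), and the fact that the $\omega_v$ of one depth add up to at most $N$.

{\em Coordinates in no link.} Here $z_e=0$. For each depth $i$, we have
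\begin{equation}\label{eq:transient}
\sum_{v\text{ of depth }i}\omega_v\ell_v(e)\le\sum_s\ell_s(e)+2N .
\end{equation}
To see this, compare $\ell_v(e)$ with $\ell_s(e)$ for the idle rounds $s$ of $v$. If $v$ was opened with $V_e>k^i$, then $\ell_v(e)=1\le\ell_s(e)$. The other windows form an initial segment, and the last of them has $\ell_v(e)\le k^i$. In the earlier ones, $\ell_v(e)-\ell_s(e)$ is at most the variation of $\ell_e$ during $v$, and these variations add up to at most $k^i$. Each window has $N/k^i$ rounds, so (\ref{eq:transient}) follows.

Since $y^*$ is feasible, its coordinates in inequality $j$ have total absolute value at most $s_j(y^*)+4$. Hence $\sum_e\ell_s(e)|y_e^*|\le Z_s+O(\beta M)$, summed over the coordinates in no link. Their total contribution is therefore at most $(d+1)\delta\sum_sZ_s+O(\delta N^2)$, and $(d+1)\delta\le1$.

{\em Links.} By Claim~\ref{cl:level}, $\sum(1+\sigma_{ee'})|y^*_e-y^*_{e'}|=O(M)$. So replacing $y^*_{e'}$ by $y_e^*$ in every link changes the sum by $O(\delta NM)$. Consider the links of class $i$. Windows of depth less than $i$ have $\ell_v=1$ on them, and contribute $O(\delta NM)$. The guesses of this class are constant during each window of depth $i$. The remaining windows therefore contribute $\sum\ip{H_v}{z_v-y^*}$, summed over the windows of depth $i$.

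This is the regret of projected gradient descent with step size $1/(\delta N)$. By the usual telescoping of squared distances \cite{Zinkevich}, it is at most
\[
O(\delta NM)+\frac1{2\delta N}\sum_{v\text{ of depth }i}\|H_v\|_2^2 .
\]
We have $|H_v(ee')|=O(\delta\omega_v\sigma_{ee'})$. This is also $O(\delta N)$, since $\omega_v\le N/k^i$ and $\sigma_{ee'}\le k^i$. Multiplying the two bounds gives $\sum_v\|H_v\|_2^2=O(\delta^2N^2\sum\sigma_{ee'})=O(\delta^2N^2M)$.
\end{proof}

By the convexity of $F$ and the inequality $-xe^{-x}\ge e^{-x}-1$,
\[
\ip{g_s}{\tilde y_s-y^*}\ge F(\tilde y_s)-\OPT+\sum_j\beta\psi_j(\tilde y_s)\big(s_j(y^*)-s_j(\tilde y_s)\big)\ge\Phi(\tilde y_s)-\OPT-\frac{\eps M}2+Z_s .
\]
The last epoch has at least $N/2$ idle rounds. By Claims~\ref{cl:telescope} and~\ref{cl:regret}, one of them satisfies
\[
\Phi(\tilde y_s)\le\OPT+\eps M/2+O(\delta N).
\]
Now $\delta N=O(M/C_1)$, and $\Phi(y)$ never increases. By (\ref{eq:bounds}), the final point has $F(y)\le\Phi(y)\le\OPT+\eps M$. Claim~\ref{cl:level} bounds its violations.

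\subsection{Implementation}\label{sec:impl}

It remains to run an epoch in time $k^{O(1)}M^{1+o(1)}$. We use one main copy of the structure for test (a), and a constant number of copies for each depth. We show below that an epoch has $O(N)$ refreshes.

\paragraph{The subroutines.} By (\ref{eq:var}), at most $N/k^{i-1}$ coordinates have $V_e>k^{i-1}$. A refresh puts $O(1)$ further coordinates into at most $k$ sets $J_v$ of each depth. Hence $\sum_v|J_v|=O(kN)$. Let $g_v$ be the gradient when $v$ is opened. Between consecutive windows of one depth, $g_v$ and $\ell_v$ change only at refreshed coordinates. The vector $p_v-\omega_vg_v$ is supported on the coordinates refreshed during $v$ and on the sets $J_w$ of its descendants, and we store it explicitly. So all calls to Lemmas~\ref{lem:extract} and~\ref{lem:project} can be prepared and executed within the time bound. The guesses of class $i$ lie in $J_v$, so their updates are affordable too.

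\paragraph{Access to $Y_v$.} Let $\nu'=\nu^2/(100(d+1))$, and let $n_v$ be the number of rounds of $v$. When $v$ is opened, one copy replays the steps that make up $C_v$, scaled by $n_v/\rho_v$, with listing threshold $\nu'$. Another copy does the same when $v$ is closed. The scaled steps have total size at most $n_v$, so this is within the time bound. While $v$ is open, the difference of the two registers gives any entry of $C_v$. Summing over ancestors gives any entry of $Y_v$.

Let $J_v^+$ consist of $J_v$ and the coordinates listed during the first replay. Then
\begin{equation}\label{eq:flat}
\ell_v(e)\,|C_v(e)|\,n_v/\rho_v\le2\nu'\qquad\forall e\notin J_v^+ .
\end{equation}

For test (b) we use
\[
\ip{g_v}{Y_v}=\ip{g_u}{Y_u}+\ip{g_v-g_u}{Y_u}+\ip{g_v}{C_v}.
\]
The middle term involves only coordinates refreshed since $u$ was opened. The last is supplied by Lemma~\ref{lem:project}, with $p$ a fixed inverse-polynomial multiple of $g_v$. The value $\ip g{\tilde y}$ is maintained directly.

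\paragraph{The point and its snapshot.} We store $y=x/A$, where $A=1$ at the start of the epoch. Move (a) adds $A\nu^2\Delta$ to the register of the main copy, whose listing threshold is $\nu'$. Move (b) adds $aY_v$ to $x$ and $a$ to $A$, where $a/(A+a)=\nu^2/(2\rho_v)$. Since $\rho_v\ge N$, we always have $A\le2$ and $a\le1/\rho_v$. Thus $x$ is the sum of the starting point, the main register and $\sum_vA_vC_v$, where $A_v$ is the increase of $A$ during $v$. The numbers $\rho$ increase down the tree, so $A_v\le n_v/\rho_v$.

When $v$ is closed, a third copy of its depth replays $C_v$ scaled by $A_v$, again with threshold $\nu'$. Any entry of $y$ can now be read with $O(d)$ operations.

We also maintain an explicit estimate $\hat x$ of $x$. For the main copy and the third copies, it uses stored register values, which we read again after every move or replay in which the coordinate was listed or updated. For each open window, it includes $A_vC_v(e)$ if $e\in J_v^+$ and omits it otherwise. By (\ref{eq:flat}), each of these $2d+3$ parts has error at most $2\nu'$. On a linked coordinate the error is at most $2\nu'/\ell_e$. This is because, at any one depth, either $e$ lies in every $J_v$ and is known exactly, or it lies in none and always has length $\ell_e$. So $y-\hat x/A$ satisfies (\ref{eq:close}) with $\nu^2/4$ in place of $\nu^2$.

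We refresh a pair or coordinate when $\hat x/A-\tilde y$ violates (\ref{eq:close}) there with $\nu^2/2$ in place of $\nu^2$. This maintains (\ref{eq:close}). Each $\hat x_e$ is an affine function of $A$, and the coefficients change $k^{O(1)}M^{1+o(1)}$ times in total. Between changes, the quantities inside the absolute values are monotone in $A$, so a priority queue keyed by $A$ finds the violations. Each refresh accounts for a movement of at least $\nu^2/4$, in the local norm, on its own coordinates. The total movement in an epoch is at most $\nu^2N$, so there are at most $4N$ refreshes. This completes the proof of Theorem~\ref{thm:side}. \qed

\section{Relation to previous work}\label{sec:previous}

\subsection{The flow-type convex program}

Suppose that agent $i$ owns exactly good $i$. The program of \cite{DGV} has a money circulation $y$, prices $p$ equal to its node throughputs, and inverse bang-per-buck values $\beta$ with $u_{ij}\beta_i\le p_j$. As in the proof there that the objective is nonnegative, it can be rewritten as
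\[
\sum_ip_i\log\frac{p_i}{\beta_i}-\sum_{ij}y_{ij}\log u_{ij}=\sum_{ij}y_{ij}\log\frac{p_j}{u_{ij}\beta_i}.
\]
With $q_j=\log p_j$ and $q_i=\log\beta_i$, this is the part of the gap (\ref{eq:gap}) that comes from the arcs $ij$. Our gap differs in three ways. Throughputs may deviate from prices at a quadratic cost, which lets us solve the step problems crudely. Subsidies keep the prices in a polynomial range. Box arcs keep each step in a region where the exponential function is nearly linear.

\subsection{Origins of the techniques}

Optimizing over a network by many minimum-ratio steps on a lazily updated point is due to Chen et al.\ \cite{CKLPPS}, and the data structures we use are those of \cite{CKLMP,BCKLMPS}. Those algorithms treat objectives that are separable over the arcs. Jiang, Li, Sidford and Zhang \cite{JLSZ} recently gave a fast algorithm for sums of convex functions of two variables, with Fisher markets among the applications. Links are a different extension, and some bound on their stiffness is to be expected, since flows with exact equal-flow constraints encode general linear programming \cite{Itai}.

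The sequence of subsidized markets is a nonlinear counterpart of the gradual removal of damping by which Cohen et al.\ \cite{CKPPSV} compute stationary distributions. Our central states are modelled on the wide neighborhoods of primal-dual interior point methods \cite{KMY}. The alternation of node and edge reduction in Lemma~\ref{lem:factor} follows Spielman and Teng \cite{ST}, and deleting a least congested edge between two portals is an idea from M\k{a}dry's $j$-trees \cite{Madry}. In Section~\ref{sec:side}, the exponential penalties are as in \cite{PST} and move (b) is a Frank--Wolfe type step. The slowly moving target in Lemma~\ref{lem:project} is in the spirit of Blackwell's approachability \cite{Blackwell}, and composing crude solvers in stages is in the spirit of Sherman \cite{Sherman}.

To our knowledge, two ingredients are new. The first is that a directed Laplacian can be written with links of almost-linear total stiffness. The second is that the failures of a descent method can be used to learn the optimal values on all links, each at a rate proportional to its own stiffness.

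\end{document}
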